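\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{step}{Step}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ppp}{\mathfrak{P}}
\newcommand{\norm}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
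\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{The Least Genus of a Curve on a Compact Shimura Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Notation and Convention}

Curves are closed, reduced and irreducible, and $g(C)$ is the geometric genus. The absolute discriminant of a number field $E$ is $D_E$, and $\norm$ is the absolute norm of ideals. The ball $\BB^n$ has holomorphic sectional curvature $-1$, and $\BB^1\times\BB^1$ has the Riemannian product metric. We write $\omega$ for the K\"ahler form. For a divisor $Z=\sum n_iC_i$ with distinct $C_i$, we put $\|Z\|=\sum|n_i|\vol(C_i)$. Subscripts on $\ll$ and $\gg$ list the parameters on which the implied constant depends.

\section{Introduction}

Mazur's theorem on torsion points \cite{Maz77} is the model for many uniform boundedness conjectures. Over complex function fields, these conjectures predict that a large Shimura variety has no curves of small genus outside its special subvarieties. In dimension one the rate of growth is known: the genus and the gonality of a congruence Shimura curve grow linearly with its area \cite{Zog91,Abr96}. In higher dimension, lower bounds have been obtained from the volume estimates of Hwang and To \cite{HwT02}, mostly for a fixed group and growing level, as in \cite{BT18}.

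Z.~Li \cite{Li25} treated two families of compact surfaces in which the field of definition of the group varies. We recall them in slightly greater generality. Let $K$ be a totally real field of degree $\ell$ and discriminant $D$, let $F/K$ be a CM extension, and let $h$ be a Hermitian form on $F^r$.

\begin{equation}\label{pic}\tag{\textbf{Picard}}
\parbox{\dimexpr\linewidth-8em}{Here $\ell\ge2$ and $r=3$. The form has signature $(2,1)$ at one real place $\sigma_1$ and is definite at the others. Put $\DD=\BB^2$, $m=1$ and $E/E_0=F/K$.}
\end{equation}
\begin{equation}\label{hil}\tag{\textbf{Hilbert}}
\parbox{\dimexpr\linewidth-8em}{Here $\ell\ge4$, $r=2$, and $K$ is quadratic over a field $K_0$. The form has signature $(1,1)$ at the two places $\sigma_1,\sigma_2$ above one real place of $K_0$ and is definite at the others. Put $\DD=\BB^1\times\BB^1$, $m=2$ and $E/E_0=K/K_0$.}
\end{equation}

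In both settings let $G=\SU(h)$, let $U=\prod U_\pp$ be a compact open subgroup of $G(\mathbb A_{K,f})$, and put
\[
\Gamma=G(K)\cap U,\qquad X=\Gamma\backslash\DD,\qquad V=\vol(X).
\]
This includes the groups $\SU(h)\cap\SL_r(\OO_F)$ of \cite{Li25}. A curve on $X$ is \emph{special} if it is totally geodesic; see \cite{CS} for the classification of these curves.

The main theorems of \cite{Li25} say that for $D$ above a threshold $D_0(g)$, there is no curve of genus $g$ in \eqref{pic}, and there are only finitely many, all special, in \eqref{hil}. No rate of growth is stated there. We find the correct rate in the first setting.

\begin{theorem}\label{thm:picard}
In the setting \eqref{pic}, the following hold.
\begin{enumerate}[label=(\alph*)]
\item Every curve $C\subset X$ satisfies $g(C)+1\gg_\ell D^{3/2}$.
\item Every non-special curve satisfies $g(C)+1\gg_{\ell,\eps}D^{2-\eps}$.
\item For every $K$ there are $F$ and $h$ such that, for $\Gamma=\SU(h)\cap\SL_3(\OO_F)$, the surface $X$ contains a special curve of genus at most $D^{3/2}$.
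\end{enumerate}
\end{theorem}

Thus one can take $D_0(g)\ll_\ell(g+1)^{2/3}$, and the exponent is optimal in every degree. For non-special curves, the natural measure of size is $V$.

\begin{theorem}\label{thm:nonspecial}
In either setting, if $D$ is large in terms of $\ell$, every non-special curve $C\subset X$ satisfies
\[
g(C)\gg_{\ell,\eps}V^{1-\eps}/D_E .
\]
The right side is $\gg_\ell V^{1/2-\eps}$ in \eqref{pic} and $\gg_\ell V^{1/3-\eps}$ in \eqref{hil}. The bound improves to $g(C)\gg_{\ell,\eps} V^{1-\eps}$ in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item the Riemann hypothesis holds for $\zeta_E$;
\item in \eqref{pic}, $F=K(\sqrt\beta)$ for a fixed algebraic number $\beta$;
\item in \eqref{hil}, $K_0$ is fixed and $K$ lies outside an exceptional set, depending on $\eps$, which contains $O_{K_0,\eps}(y^\eps)$ fields with $D\le y$.
\end{enumerate}
The constant also depends on $\beta$ in (ii) and on $K_0$ in (iii). Conversely, every $X$ contains non-special curves of genus $\ll_\ell V$.
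\end{theorem}

Both theorems come from an inequality whose constants do not depend on the fields. Call a rational prime $p$ \emph{good} if $p\nmid2D$ and $U_\pp$ is hyperspecial for all $\pp\mid p$. A \emph{split prime} is a prime of $E_0$ that splits in $E$.

\begin{theorem}\label{thm:volume}
There are absolute constants $c_0,c_1>0$ with the following property. Let $p_0,p,p'$ be distinct good primes, and let $Q$ be the norm of a prime of $K$ above $p_0$. Suppose that there are split primes of norms $q,q'$ above $p,p'$. Then every non-special curve $C\subset X$ satisfies
\[
\vol(C)\ge \frac{c_0\,V}{Q^{c_1}\max(q,q')^2}.
\]
\end{theorem}

We do not prove the bound $V^{1-\eps}$ unconditionally for all fields, because we cannot always find split primes of norm much below $D_E^{1/2}$. The same difficulty makes the exponent $2$ in Theorem~\ref{thm:volume} essential for Theorem~\ref{thm:picard}. We use the Brauer--Siegel theorem, so the constants in our general genus bounds are ineffective.

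The proof turns a non-special curve of small volume into a rational function of small degree, by means of the Eichler--Shimura congruence relation. The spectral gap rules out such functions. This strategy comes from the study of automorphisms of modular curves, by Kenku and Momose \cite{KM88} and by Dose, Lido and Mercuri \cite{DLM}. Recognizing special subvarieties by their behaviour under Hecke operators is an idea of Edixhoven and Yafaev \cite{EY03}. The congruence relation for split PEL groups is due to Wedhorn \cite{Wed00}, and Hecke polynomials are applied to special curves in \cite{BBJ}. We prove the version for divisors that we need, using one-dimensional $p$-divisible groups as in \cite{HT01}.

The relation produces numerically trivial divisors, which need not be principal. Applying it twice would give the exponent $4$ in Theorem~\ref{thm:volume}, which is too large. We show that one application suffices, at $p$ if inertia at $p$ fixes the curve, and at $p'$ otherwise. To pass from volume to genus, we follow the repulsion method of \cite{Li25}, with independent proofs.

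\section{Background}

\subsection{Volumes and small primes}

Let $N_X$ be the product of the primes that are not good.

\begin{lemma}\label{lem:prasad}
We have $V\gg_\ell D_E^2\ge D^4$ in \eqref{pic} and $V\gg_\ell D_E^{3/2}$ in \eqref{hil}. In both settings, $N_XD_E\ll_\ell V^2$.
\end{lemma}
\begin{proof}
Choose parahoric subgroups $U_\pp^+\supset U_\pp$. By Prasad's formula \cite[Theorem 3.7]{Pra89}, up to factors bounded in terms of $\ell$, the volume $V$ is $D^4(D_F/D^2)^{5/2}$, respectively $D^{3/2}$, times $\prod_\pp e_\pp[U^+_\pp:U_\pp]$. The local factors satisfy $e_\pp>1$, and $e_\pp\ge\norm\pp-1$ if $\pp\nmid D_E$ and $U_\pp^+$ is not hyperspecial \cite[Proposition 2.10]{Pra89}. A hyperspecial group is generated by pro-$p$ subgroups, so its proper open subgroups have index at least $p$. Hence each prime factor $p\nmid 2D_E$ of $N_X$ contributes at least $p-1\ge\sqrt p$.
\end{proof}

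\begin{lemma}\label{lem:primes}
Let $N$ be a positive multiple of $D_E$. There is a split prime whose norm is a rational prime $p\nmid N$ with $p\ll_{\ell,\eps}D_E^{1/2}N^\eps$. Under the Riemann hypothesis for $\zeta_E$, one can take $p\ll_\ell(\log N)^5$.
\end{lemma}
\begin{proof}
It suffices to find a prime of $E$ of norm $p\nmid N$. Let $\eps<1/2$, $\eta=\eps/10$ and $x=cD_E^{1/2}N^\eps$, with $c$ large in terms of $\ell,\eps$. Fix a smooth $w\ge0$ of integral $1$, compactly supported in $(0,1)$. Mellin inversion and the convexity bound on the line of real part $\eta$ give
\[
\sum_{\mathfrak a\subset\OO_E}w(\norm\mathfrak a/x)=x\operatorname{Res}_{1}\zeta_E+O_{\ell,\eps}(D_E^{1/2}x^\eta).
\]
The residue is $\gg_{\ell,\eps}D_E^{-\eta}$ by Brauer--Siegel. So there are $\gg_{\ell,\eps}xN^{-\eta}$ ideals of norm at most $x$. Among them, the number whose prime factors all divide $N$ or have residue degree at least two is at most
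\[
x^{3/4}\zeta(3/2)^{\ell}\prod_{p\mid N}(1-p^{-3/4})^{-2\ell}\ll_{\ell,\eps}x^{3/4}N^\eta .
\]
This is smaller when $c$ is large, which proves the first claim.

Under the Riemann hypothesis, $\sum_{\norm\ppp\le x}\log\norm\ppp=x+O_\ell(x^{1/2}\log^2(xD_E))$. The unwanted primes contribute $O_\ell(x^{1/2}+\log N)$, and the second claim follows.
\end{proof}

\subsection{Hecke operators and special curves}

In the rest of this section $\Gamma$ is torsion-free. Then $X$ is smooth, its canonical class is ample, and $\vol(C)$ is a fixed multiple of the canonical degree of $C$. A lift to $\DD$ of a special curve is determined by its stabilizer, a finitely generated subgroup of $\Gamma$. So there are only countably many special curves.

Let $S$ be a finite set of primes of $K$ at which $U$ is hyperspecial, and let $G_S=\prod_{\pp\in S}G(K_\pp)$. The complex Hecke algebra $\HH_S$ of $(G_S,U_S)$ is an integral domain by the Satake isomorphism. By strong approximation it acts on complex divisors on $X$. An operator is \emph{integral} if it is an integer combination of double cosets. Integral operators preserve principal divisors. A double coset multiplies the volume of a curve by its degree.

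\begin{lemma}\label{lem:injective}
If a divisor $Z$ has a non-special component and $0\ne T\in\HH_S$, then $TZ$ has a non-special component.
\end{lemma}
\begin{proof}
Let $C$ be such a component, and let $\tilde C$ be an irreducible component of its preimage in $\DD$. The connected algebraic monodromy group $H$ of $C$ is semisimple, and $\tilde C$ lies in an orbit of $H(\RR)^0$ that is a totally geodesic complex submanifold \cite[3.6, 3.7]{Moo98}. This orbit must be $\DD$, so $H(\RR)^0$ maps onto $\Aut(\DD)^0$. The Lie algebra of the stabilizer of $\tilde C$ in $\Aut(\DD)^0$ is therefore an ideal. It is zero, since $\tilde C$ is neither all of $\DD$ nor a fibre of the bidisc. Thus the stabilizer $\Lambda$ of $\tilde C$ in $G(K)$ acts properly discontinuously. As $\Lambda\cap\Gamma$ is cocompact on $\tilde C$, it has finite index in $\Lambda$.

Let $\phi_Z(g)$ be the multiplicity of $g\tilde C$ in the preimage of $Z$. This is a nonzero function on $\Gamma\backslash G(K)$. It is supported on finitely many double cosets $\Gamma g\Lambda$, and each is a finite union of cosets of $\Gamma$. So it has finite support. Moreover $\phi_{TZ}=T*\phi_Z$.

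The set $\Gamma\backslash G(K)=U\backslash G(\mathbb A_{K,f})$ is a disjoint union of copies of $U_S\backslash G_S$. Let $\phi\ne0$ be the restriction of $\phi_Z$ to one of them, and put $\phi^*(g)=\overline{\phi(g^{-1})}$. Then $\phi*\phi^*$ is a nonzero element of $\HH_S$. Hence $T*\phi*\phi^*\ne0$, and so $\phi_{TZ}\ne0$.
\end{proof}

\subsection{Two consequences of the theory of automorphic forms}

\begin{lemma}\label{lem:delta}
Let $U_{\pp_0}$ be hyperspecial and $Q=\norm\pp_0$. There is a nonzero integral $\Delta\in\HH_{\{\pp_0\}}$, independent of the level away from $\pp_0$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\|\Delta Z\|\le Q^{c_1}\|Z\|$ for all $Z$, with $c_1$ absolute;
\item if $Z$ is numerically trivial, then $\Delta Z$ is torsion in $\Pic(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A numerically trivial divisor has a multiple in $\Pic^0(X)$. So for (b) it suffices that $\Delta$ kill $H^1(X,\CC)$. In \eqref{hil} this group is zero \cite{MS63}, and we take $\Delta=1$.

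In \eqref{pic} we use Rogawski's theorem \cite{Rog90}, as stated in \cite[Theorem 3.2 and its proof]{DR15}. An automorphic representation of $\mathrm U(h)$ contributing to $H^1$ has Arthur parameter $(\lambda\otimes\mathrm{St})\oplus\nu$ over $F$. Here $\mathrm{St}$ is the standard representation of $\SL_2$, and $\lambda,\nu$ are Hecke characters, with $\lambda$ extending the quadratic character of $F/K$.

If $\pp_0$ is inert in $F$, the Satake parameter is $\alpha=-Q^{\pm1}$. The Hecke operator $T$ of degree $Q^4+Q$ acts by $Q^2(\alpha+\alpha^{-1})+Q-1$, and we take $\Delta=T+Q^3+1$.

If $\pp_0$ splits, two of the three Satake parameters $\alpha_i$ have ratio $Q$. Take $\Delta$ with Satake transform $Q^6\prod_{i\ne j}(Q-\alpha_i/\alpha_j)$. This has degree zero in the $\alpha_i$, so it belongs to the Hecke algebra of $\SL_3$. The standard operators $T_1,T_2,T_3$ of $\GL_3$ have transforms $Qe_1,Qe_2,e_3$, where the $e_i$ are the elementary symmetric functions. Thus $\Delta$ is a universal integer polynomial in $Q,T_1,T_2,T_3^{-1}$, which gives integrality and (a).
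\end{proof}

The next lemma is a form of the inequality of Bourguignon, P.~Li and Yau \cite{BLY94}.

\begin{lemma}\label{lem:principal}
There is an absolute $c_2>0$ such that $\|Z\|\ge c_2V$ for every nonzero principal divisor $Z$ on $X$.
\end{lemma}
\begin{proof}
The first eigenvalue $\lambda_1(X)$ has an absolute positive lower bound. For quaternion algebras, and so in \eqref{hil}, the Jacquet--Langlands correspondence and \cite{GJ78} give $\lambda_1\ge3/16$. In \eqref{pic}, restrict to the special unitary group of a plane in $F^3$ that is indefinite at $\sigma_1$. By \cite{BS91}, the restriction of an automorphic representation is weakly contained in the automorphic spectrum of this subgroup. The bound $3/16$ then gives an absolute rate of decay for the nontrivial spherical functions of $\SU(2,1)$ occurring on $X$, and this bounds $\lambda_1$ below.

Write $Z=\operatorname{div}f$ and regard $f$ as a map to the unit sphere $S^2$. By Hersch's lemma, after a M\"obius transformation of $S^2$ its three coordinates $f_i$ have mean zero. They are bounded and smooth off a finite set, and
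\[
\sum_i\int_X|\nabla f_i|^2=2\int_Xf^*\omega_{S^2}\wedge\omega=4\pi\|Z\|,
\]
because a fibre has volume $\|Z\|/2$. So they lie in $W^{1,2}(X)$. Since $\sum f_i^2=1$, we get $\lambda_1V\le4\pi\|Z\|$.
\end{proof}

\section{Geometry of elliptic points}

We again allow torsion in $\Gamma$. This section shows that elliptic points have little effect on the genus.

\begin{proposition}\label{prop:genus}
Let $D$ be large in terms of $\ell$. Let $C\subset X$ be a curve, assumed non-special in \eqref{hil}. Then $\vol(C)\le16\pi(g(C)-1)$.
\end{proposition}

Let $\Gamma'$ be the subgroup of $\Gamma$ acting trivially modulo $3$ on a $\Gamma$-stable lattice in $F^r$. It is normal and torsion-free, of index at most some $\mu=\mu(\ell)$. Put $X'=\Gamma'\backslash\DD$. Let $C'$ be the normalization of a component of the preimage of $C$ in $X'$.

\subsection{Injectivity radius}

Suppose that $\gamma\in\Gamma$ moves some point by at most $R$. The eigenvalues of $\operatorname{Ad}\gamma$ are algebraic integers of degree at most $8\ell$ whose conjugates are bounded in terms of $R$. So they lie in a finite set depending only on $\ell$ and $R$. A nontrivial element of $\Gamma'$ has positive translation length, which can be read off from the conjugates of these eigenvalues. Hence there is $a=a(\ell)\in(0,1)$ such that
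\begin{equation}\label{eq:inj}
\text{every nontrivial element of $\Gamma'$ moves every point by more than $4a$.}
\end{equation}

In \eqref{pic}, the characteristic polynomial of $\operatorname{Ad}\gamma$, for $1\ne\gamma\in\Gamma'$, has a root off the unit circle at $\sigma_1$ and at no other real place. Its coefficients therefore generate $K$. So in this setting \eqref{eq:inj} holds for any given value of $a$ once $D$ is large.

Whenever \eqref{eq:inj} holds, a ball of radius $a$ meets the fixed loci of at most $\mu$ elements of $\Gamma$. Indeed, such elements move the centre by at most $2a$, so no two lie in the same coset of $\Gamma'$.

\subsection{A multiplicity bound}

Write $\omega=-2i\partial\bar\partial\log\kappa$, where $\kappa=1-|z_1|^2-|z_2|^2$ on the ball and $\kappa=(1-|z_1|^2)(1-|z_2|^2)$ on the bidisc. A \emph{core} is an $\Aut(\DD)$-translate of one of the following sets $Y$, each listed with a function $\phi$.
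\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
$\DD$ & either & ball & bidisc & bidisc\\\hline
$Y$ & $\{0\}$ & $z_1=0$ & $z_2=z_1$ & $z_2=\bar z_1$\\\hline
$\phi$ & $1$ & $z_1$ & $z_1-z_2$ & $1-z_1z_2$\\\hline
\end{tabular}
\end{center}
Put $u_Y=|\phi|^2/\kappa$. This is $\sinh^2$ or $\cosh^2$ of half a hyperbolic distance, or a product of two such $\cosh^2$. So it depends only on $Y$, it is bounded at bounded distance from $Y$, and it tends to infinity with the distance. For $u=u_Y$ and an absolute $c\ge1$,
\begin{equation}\label{eq:core}
2i\partial\bar\partial\log u=\omega+4\pi[\phi=0],\qquad
2i\,\partial\log u\wedge\bar\partial\log u\le c\,\frac{1+u}{u}\,\omega .
\end{equation}

\begin{lemma}\label{lem:cores}
Let $\YY$ be a $\Gamma'$-invariant set of cores, none of which covers the image of $C'$. Suppose that each ball of radius $R$ meets at most $\mu$ of them. Consider the points of $C'$ with a lift that either lies on a complex curve in $\YY$, or lies on a member of $\YY$ and is the unique fixed point of an element of $\Gamma$. Their number is $o(1)\vol(C')$ as $R\to\infty$, uniformly for fixed $\ell$.
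\end{lemma}
\begin{proof}
Choose $t=t(R)\to\infty$ so that $\{u_Y\le2t\}$ lies within distance less than $R$ of $Y$. Fix a smooth $\chi\ge0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\alpha=1/(2c)$, and define $f$ by
\[
f'(\log u)=(1+u)^{-\alpha}\chi(u/t),\qquad f(\log u)=0\ \text{ for }u\ge2t.
\]
On $\{u\le t\}$ we have $f''=-\alpha f'u/(1+u)$, so \eqref{eq:core} gives
\[
2i\partial\bar\partial f(\log u)\ge\tfrac12(1+u)^{-\alpha}\omega+4\pi[\phi=0].
\]
On $\{t\le u\le2t\}$ the left side is at least $-O(t^{-\alpha})\omega$.

The sum $\sum_{Y\in\YY}f(\log u_Y)$ descends to $X'$, and the integral of its $\partial\bar\partial$ over $C'$ is zero. Therefore the number of points of the first kind is $O(\mu t^{-\alpha})\vol(C')$. The same bound holds for the volume of the part of $C'$ within distance $1$ of a member of $\YY$.

For points of the second kind, take balls of radius $a(\ell)$ about the fixed points. They embed in $X'$ and overlap at most $\mu$ times. By Lelong's inequality \cite{HwT02}, each contains volume at least $\pi a(\ell)^2$ for every branch of $C'$ through its centre. The volume bound now completes the proof.
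\end{proof}

\subsection{Repulsion of elliptic points in the bidisc}

In \eqref{hil} we have $G=\SL_1(B)$ for a quaternion division algebra $B$ over $K$. A noncentral element of $\Gamma$ fixes at most one point of $\DD$. We call such points \emph{elliptic}.

\begin{lemma}\label{lem:repulsion}
In \eqref{hil}, let $D$ be large in terms of $\ell$ and $R$. There is a $\Gamma$-invariant set of cores that covers all elliptic points, such that each ball of radius $R$ meets at most two of its members.
\end{lemma}
\begin{proof}
Let $\OO$ be the order $\OO_K[\Gamma]$. Consider a noncommuting set $S\subset\OO^1$ whose elements move a common point by at most $R'$. The trace field $K'$ of $\langle S\rangle$ is generated by the traces of products of at most three elements of $S$. Also, $B'=K'[S]$ is a quaternion algebra with $B'\otimes_{K'}K=B$; see \cite[\S\S3.2, 3.5]{MR03}. These traces lie in a finite set depending on $\ell$ and $R'$. Hence $K'\ne K$ for large $D$.

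Every real place of $K$ above $\sigma_1|_{K'}$ splits $B$. So these places are exactly $\sigma_1$ and $\sigma_2$, and $B'$ splits at exactly one real place. By Skolem--Noether, the two resulting maps $B'\to\mathrm{Mat}_2(\RR)$ are conjugate by a unique element of $\mathrm{PGL}_2(\RR)$. The graph of this holomorphic or antiholomorphic isometry is a core $Y(B')$, stable under $B'^1$. Two nested algebras of this kind have the same core.

Let $x\ne x'$ be elliptic points at distance at most $2R$, fixed by $\gamma,\gamma'$. These elements do not commute, so they define a core $Y$. It contains $x$, the unique fixed point of $\gamma$. The order $\mathfrak o=\OO_{K'}[\gamma,\gamma']$ is determined up to isomorphism by the traces of $\gamma,\gamma',\gamma\gamma'$, which leaves finitely many possibilities. The group $\mathfrak o^1$ is cocompact on $Y$. So for every $y\in Y$ it has generators that move $y$ by an amount bounded in terms of $\ell$ and $R$.

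If two cores obtained in this way meet a ball of radius $R$, apply the first two paragraphs to the union of two such generating sets. For large $D$, the cores coincide. Take all these cores, together with the elliptic points at distance more than $2R$ from all other elliptic points.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:genus}]
Let $d$ be the degree of $C'$ over the normalization of $C$, and let $e$ be the number of ramification points. Each of them has a lift fixed by some $\gamma\in\Gamma$ that acts nontrivially on the corresponding branch.

In \eqref{hil}, apply Lemma~\ref{lem:cores} to the cores of Lemma~\ref{lem:repulsion}. In \eqref{pic}, apply it to all fixed loci of noncentral elements, except lines covering the image of $C'$. The fixed locus of $\gamma$ is not among these exceptions. Indeed, distinct $\Gamma'$-translates of a fixed line are disjoint because $\Gamma'$ is normal and torsion-free, so $\gamma$ would otherwise fix the branch pointwise.

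In both cases, $8\pi\mu e\le\vol(C')$ for large $D$. The holomorphic sectional curvature of $\DD$ is at most $-1/2$. Gauss--Bonnet and Riemann--Hurwitz give
\[
\vol(C')\le4\pi(2g(C')-2)\le8\pi d\,(g(C)-1)+4\pi\mu e .
\]
Since $\vol(C')=d\vol(C)$, the result follows.
\end{proof}

\section{The congruence relation for divisors}\label{sec:congruence}

Fix a good prime $p$ and a split prime of norm $q$ above it. Let $\pp_1,\dots,\pp_m$ be the primes of $K$ above this split prime. In this section we assume:
\begin{equation}\label{eq:setup}
\parbox{\dimexpr\linewidth-6em}{$p$ is unramified in $F$, each $\pp_j$ splits in $F$, and $\Gamma$ is the principal congruence subgroup of level $N\ge3$, $p\nmid N$, of an $\OO_F$-lattice $L$ that is self-dual up to a scalar at each prime above $p$.}
\end{equation}
Let $k=\overline{\FF}_p$ and $W=W(k)$, and let $\Omega$ be an algebraic closure of $W[1/p]$. Let $\varphi$ be the $q$-Frobenius of $W$, extended to $\Omega$. Identify $\CC$ with $\Omega$ so that $\sigma_j$ induces $\pp_j$.

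\subsection{The integral model}

A totally imaginary $\delta\in F$ gives a PEL datum with alternating form $\operatorname{tr}_{F/\QQ}(\delta h)$. Let $r_\tau$ be its multiplicity at $\tau:F\to\CC$, so that $r_\tau+r_{\bar\tau}=r$. At a definite place, the sign of $\delta$ decides which of $r_\tau,r_{\bar\tau}$ is zero. At each $\sigma_j$, choose the sign that gives the complex structure of $\DD$, and choose $\tau_j$ above $\sigma_j$ with $r_{\tau_j}=1$.

Let $\ppp_j\mid\pp_j$ be the prime of $F$ induced by $\tau_j$. The other embeddings inducing the $\ppp_j$ lie above distinct definite places. By weak approximation we can choose $\delta$ so that they all have $r_\tau=0$, and so that $L$ is self-dual at $p$ for the alternating form.

Let $\MM$ be Kottwitz's moduli scheme for this datum at level $N$, base changed to $W$ \cite[\S5]{Kot92}. It classifies abelian schemes $A$ up to prime-to-$p$ isogeny, with an $\OO_F$-action of signature $(r_\tau)$, a prime-to-$p$ polarization up to scalars, and a level structure. It is smooth and quasi-projective. It is proper by semistable reduction, because the Lie algebra of a nonzero torus with $\OO_F$-action contains every $\tau$, whereas some $r_\tau$ is zero.

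The surface $M=\MM_\Omega$ is a finite union of copies of the Shimura variety of the similitude group \cite[\S8]{Kot92}. A rational element of a conjugate of the level group has similitude factor $1$. Its determinant is a root of unity congruent to $1$ modulo $N$, so it is also $1$. The components of $M$ are therefore surfaces of our type, with $U$ replaced by its conjugates under adelic similitudes. One of them is $X$. They all have volume $V$, by strong approximation and because conjugation preserves Haar measure.

We have a decomposition
\[
A[p^\infty]=\prod_{j=1}^m(\GG_j\times\GG_j^\vee)\times\mathcal R,\qquad \GG_j=A[\ppp_j^\infty].
\]
Here $\GG_j$ has dimension one and $\GG_j[p]$ has order $q^r$. All multiplicities of $\mathcal R$ are $0$ or $r$. By Grothendieck--Messing theory, $\mathcal R$ with its structures lifts uniquely along nilpotent thickenings. By the Serre--Tate theorem, deforming a point of $\MM$ is thus the same as deforming the $\GG_j$ with their $\OO_F$-actions.

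\subsection{Hecke operators and Frobenius}

Let $x$ be a point of $\MM$, and let $H\subset\GG_j[p]$ be a finite flat $\OO_F$-stable subgroup. Modify $A$ by the quasi-isogeny that replaces $\GG_j\times\GG_j^\vee$ with $(\GG_j/H)\times(\GG_j/H)^\vee$. When the signature is unchanged, as it is in all cases below, we obtain a point $x_H$ of $\MM$. On $M$, put
\[
T_{j,i}\,x=\sum_{|H|=q^i}x_H\qquad(0\le i\le r).
\]
These are the standard Hecke correspondences of $\mathrm U(h)(K_{\pp_j})=\GL_r(K_{\pp_j})$, of degrees $\binom ri_q$. They act on divisors by pullback. The operator $T_{j,r}$ is an automorphism of finite order.

On $\MM_k$, take for $H$ the kernel of the $q$-Frobenius of $\GG_j$. This defines a morphism $\Phi_j:\MM_k\to\MM_k$, which is bijective on $k$-points since $k$ is perfect. Put $\Phi=\prod_j\Phi_j$.

The scheme of subgroups $H$ of a given order is projective over $\MM$. It is finite, because a one-dimensional $p$-divisible group over an algebraically closed field has finitely many subgroups of each order. Normalize $\MM$ in a Galois cover of the generic fibre that trivializes $\GG_j[p]$. By finiteness, each $H$, and so each map $x\mapsto x_H$, extends over the normalization. The unordered collection of these maps descends. Thus $T_{j,i}$ extends to a morphism $\MM\to\Sym^d\MM$, where $d$ is its degree. The same then holds for sums of products of the $T_{j,i}$.

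\begin{lemma}\label{lem:points}
On the free abelian group on $\MM(k)$, the operators $T_{j,i}$ and $\Phi_j$ all commute, and
\[
\sum_{i=0}^r(-1)^iq^{\binom i2}\,T_{j,i}\,\Phi_j^{\,r-i}=0 .
\]
\end{lemma}
\begin{proof}
Lift $x\in\MM(k)$ to $W$. Let $H_0\subset\GG_j[p](\Omega)\cong\FF_q^r$ be given by the connected part. Its dimension $e$ is at least $1$. Let $H$ be a subspace with $\dim(H\cap H_0)=a$, whose image $J$ in the \'etale quotient has dimension $b$. Over $k$, the connected--\'etale sequence splits, and the only connected subgroup of order $q^a$ is the kernel of the $q^a$-Frobenius. So the point defined by $H$ reduces to $\Phi_j^ax_J$. Counting the subspaces $H$ gives
\[
T_{j,i}\,x=\sum_{a+b=i}\binom ea_qq^{b(e-a)}\sum_{\dim J=b}\Phi_j^ax_J .
\]
Frobenius identifies the \'etale quotients at $x$ and $\Phi_jx$, and $(\Phi_jx)_J=\Phi_j(x_J)$. So $\Phi_j$ commutes with $T_{j,i}$. Hecke operators commute already on $M$, and operators with different $j$ act on different factors.

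In the alternating sum, $\Phi_j^{r-b}x_J$ has coefficient
\[
(-1)^bq^{\binom b2+be}\sum_{a=0}^e(-1)^aq^{\binom a2}\binom ea_q .
\]
This is zero by the $q$-binomial theorem.
\end{proof}

A divisor $Z$ on $M$ is defined over a finite extension of $W[1/p]$. Taking closures and special fibres gives a divisor $\bar Z$ on $\MM_k$. The next lemma lifts $\Phi^*/q$ to characteristic zero, even when $\varphi$ does not preserve the signature.

\begin{lemma}\label{lem:s}
There is a semilinear automorphism of $M$ whose action $s$ on divisors satisfies $\Phi^*\bar Z=q\,\overline{sZ}$. It preserves volumes, principal divisors, and divisors defined over $W[1/p]$. It commutes with the $T_{j,i}$ and with the Hecke operators away from $p$.
\end{lemma}
\begin{proof}
The conjugate $\MM^\varphi$ represents the same moduli problem with the signature twisted by $\varphi$. Since $\varphi$ fixes every embedding inducing $\ppp_j$, only the signature of $\mathcal R$ changes.

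Let $A$ be a point of $\MM$ over a base where $p$ is nilpotent, and let $A_0$ be its reduction modulo $p$. Divide $A_0$ by the product of the groups $\GG_j^\vee[q]$ and the kernel of the $q$-Frobenius of $\mathcal R$. This subgroup is maximal isotropic in $A_0[q]$, so the quotient inherits a prime-to-$p$ polarization and a level structure. Its $p$-divisible group is the reduction of $\prod(\GG_j\times\GG_j^\vee)$ times $\mathcal R_0^{(q)}$. Use the given lifts of the first factors and the unique lift of the last. The Serre--Tate theorem produces a point $\theta(A)$ of $\MM^\varphi$.

This defines a morphism $\theta$ of $p$-adic completions. It leaves the $\GG_j$ unchanged, so it is \'etale and commutes with $x\mapsto x_H$. It is also compatible with changes of level structure away from $p$. On the special fibre, $\theta\Phi$ sends $A$ to $A^{(q)}$. It is therefore the relative Frobenius $\mathrm{Fr}:\MM_k\to\MM_k^\varphi$. Hence $\theta$ is bijective on $k$-points, and so it is an isomorphism. By properness it algebraizes.

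Put $sZ=(\theta_*Z)^{\varphi^{-1}}$. The formula follows from $\mathrm{Fr}^*(Y^\varphi)=qY$ for divisors $Y$ on $\MM_k$. Volumes are preserved because canonical degrees are. The other claims follow from the construction.
\end{proof}

In \eqref{pic}, write $T_i=T_{1,i}$ and set
\[
P=qs^3-T_1s^2+T_2s-qT_3 .
\]
In \eqref{hil}, write $a_j=T_{j,1}$ and $b_j=T_{j,2}$, and set
\[
P=qs^4-a_1a_2s^3+(a_1^2b_2+a_2^2b_1-2qb_1b_2)s^2-a_1a_2b_1b_2s+qb_1^2b_2^2 .
\]
Adding up the degrees of the terms gives, in both cases,
\begin{equation}\label{eq:size}
\|PZ\|\le16q^2\|Z\| .
\end{equation}

\begin{proposition}\label{prop:relation}
Let $Z$ be a divisor on $M$.
\begin{enumerate}[label=(\alph*)]
\item We have $\overline{PZ}=0$ as a divisor on $\MM_k$.
\item If $Z$ is supported on $X$, has a non-special component, and has finite orbit under $s$, then $PZ\ne0$.
\end{enumerate}
\end{proposition}
\begin{proof}
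(a) Regard $P$ as a polynomial in $s$, of degree $n$. Then $\tilde P(t)=q^{n-1}P(t/q)$ is monic with integral Hecke coefficients. We claim that $\tilde P(\Phi)=0$ on the free abelian group on $\MM(k)$. In \eqref{pic} this is Lemma~\ref{lem:points}. In \eqref{hil}, that lemma says that $\Phi_j$ is a root of $t^2-a_jt+qb_j$. The roots of $\tilde P$ are the four products of a root of the first quadratic with a root of the second, which proves the claim.

Move the negative terms of $\tilde P(\Phi)$ to the other side. The two sides are morphisms $\MM_k\to\Sym^d\MM$ that agree on $k$-points. Since $\MM_k$ is reduced, they are equal.

We may assume that $Z$ is effective. After a finite extension of $W$, its closure is a Cartier divisor. This defines a Cartier divisor $Z^{(d)}$ on $\Sym^d\MM$, whose local equation is the product of the local equations at the $d$ points. Let $T$ be a monomial in the $T_{j,i}$. A point of $\MM(k)$ occurs in $Tx$ for only finitely many $x$, because the isogenies involved have bounded degree. So the pullback along $T$ of the corresponding divisor $Z^{(\deg T)}$ has no vertical component, and it is the closure of $TZ$.

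Now pull back $Z^{(d)}$ along the two equal morphisms. A term $T\Phi^i$ contributes $(\Phi^*)^i\overline{TZ}=q^i\,\overline{s^iTZ}$. We obtain $q^{n-1}\overline{PZ}=0$, and the group of divisors is torsion-free.

(b) Suppose that $PZ=0$. Let $I$ be the annihilator of $Z$ in the polynomial ring $\mathcal A=\CC[s,T_{j,i}]$. It contains $P$, and also $s^e-1$ and all $T_{j,r}^e-1$ for some $e\ge1$. The quotient of $\mathcal A$ by these last elements is a finite product of polynomial rings in $m(r-1)=2$ variables. The element $P$ is nonzero in each factor, so $\dim\mathcal A/I\le1$.

For $S=\{\pp_1,\dots,\pp_m\}$, the algebra $\HH_S$ is contained in the Hecke algebra of $\prod\GL_r(K_{\pp_j})$. So it acts on $Z$ through $\mathcal A/I$. It is a domain of transcendence degree two, and cannot inject into $\mathcal A/I$. Hence a nonzero element of $\HH_S$ kills $Z$. This contradicts Lemma~\ref{lem:injective}.
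\end{proof}

\subsection{Divisors with zero reduction}

\begin{lemma}\label{lem:kernel}
Let $Z$ be a divisor on $M$ with $\bar Z=0$. Then $Z$ is numerically trivial. If its class in $\Pic(M)$ is torsion, its order is a power of $p$. If in addition $Z$ is defined over $W[1/p]$, then $Z$ is principal.
\end{lemma}
\begin{proof}
Specialization preserves intersection numbers. It is injective on $\Pic(M)[n]=H^1(M,\mu_n)$ for $p\nmid n$, by smooth proper base change. This proves the first two claims.

For the last one, let $\mathcal X$ be a connected component of $\MM$, with $p$-adic completion $\hat{\mathcal X}$. The class of $Z$ is a torsion element of the kernel of $\Pic(\mathcal X)\to\Pic(\mathcal X_k)$. Since $H^0(\mathcal X_k,\OO)=k$, global functions and units on $\mathcal X_k$ lift to $\mathcal X$. It follows that $H^1(\mathcal X,\OO)$ is torsion-free and that the kernel is $H^1(\hat{\mathcal X},1+p\OO)$. As $p$ is odd, $p^{-1}\log$ identifies these two groups.
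\end{proof}

\section{Proof of main theorems}

\subsection{Proof of Theorem~\ref{thm:volume}}

\begin{step}
\textit{Reduction to principal level.}
In \eqref{hil}, the surface depends on $(F,h)$ only through the quaternion algebra $B$, which is split above $p_0pp'$. Choose a new CM field $F$ that is split at these primes and nonsplit wherever $B$ ramifies. Then $F$ embeds in $B$, and the reduced norm is a Hermitian form on the $F$-plane $B$ with special unitary group $G$. We use this presentation.

In both settings, choose a lattice $L$ that, above $p_0pp'$, is self-dual up to scalars and has stabilizers $U_\pp$. Then $\Gamma$ contains the principal congruence subgroup of some level $N\ge3$ prime to $p_0pp'$. Passing to this cover multiplies $V$ by its degree. A curve above $C$ has volume at most the degree times $\vol(C)$. So we may assume \eqref{eq:setup} for both $p$ and $p'$.

Section~\ref{sec:congruence} now gives $(M,s,P)$ for $p$ and $(M',s',P')$ for $p'$, and $X$ is a component of both $M$ and $M'$. Let $\Delta$ be the operator of Lemma~\ref{lem:delta} for the given prime above $p_0$. It acts on every component. By Lemma~\ref{lem:principal}, it suffices to find a nonzero principal divisor $Z$ on $M$ or $M'$ with
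\begin{equation}\label{eq:goal}
\|Z\|\le32\,Q^{c_1}\max(q,q')^2\vol(C).
\end{equation}
\end{step}

\begin{step}
\textit{Reduction to finite orbits.}
Suppose that $M$ or $M'$ has infinitely many curves of volume $\vol(C)$. These have fixed canonical degree, so they are parametrized by a variety of positive dimension. Special curves are countable. Hence there are distinct non-special curves $C_1,C_2$ of this volume that are algebraically equivalent. By its construction $\Delta$ kills $\Pic^0$, so $Z=\Delta(C_1-C_2)$ is principal. It is nonzero by Lemma~\ref{lem:injective}, and it satisfies \eqref{eq:goal}.

We may therefore assume that there are finitely many such curves. Each of them then has finite orbit under $s$, respectively $s'$.
\end{step}

\begin{step}
\textit{The case where $C\subset M$ is defined over $W[1/p]$.}
Put $Z=P\Delta C=\Delta PC$. It is nonzero by Lemma~\ref{lem:injective} and Proposition~\ref{prop:relation}(b). Both $PC$ and $Z$ have zero reduction by Proposition~\ref{prop:relation}(a). So $PC$ is numerically trivial, and $Z$ is torsion by Lemma~\ref{lem:delta}. Since $Z$ is defined over $W[1/p]$, it is principal by Lemma~\ref{lem:kernel}. The bound \eqref{eq:goal} follows from \eqref{eq:size}.
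\end{step}

\begin{step}
\textit{The remaining case.}
There is $\tau\in\operatorname{Gal}(\Omega/W[1/p])$ with $\tau C\ne C$. The curve $\tau C$ lies on $X$, and it has the same volume and the same reduction as $C$. Put
\[
Z_0=\Delta(\tau C-C)=\tau(\Delta C)-\Delta C .
\]
This divisor has zero reduction at $p$. By Lemmas~\ref{lem:delta} and~\ref{lem:kernel}, its class in $\Pic(X)$ is torsion of $p$-power order. It has a non-special component by Lemma~\ref{lem:injective}.

Regard $Z_0$ as a divisor on $M'$ and put $Z=P'Z_0$. By Step 2 and Proposition~\ref{prop:relation}, $Z$ is nonzero and has zero reduction at $p'$. Its order is a power of $p$ because $P'$ preserves principal divisors. Its order is also a power of $p'$ by Lemma~\ref{lem:kernel}. So $Z$ is principal, and \eqref{eq:size} again gives \eqref{eq:goal}.\qed
\end{step}

\subsection{Proof of Theorem~\ref{thm:nonspecial}}
\setcounter{step}{0}

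\begin{step}
\textit{The general bound.}
By Lemma~\ref{lem:prasad}, there is a good prime $p_0\ll_\ell\log V$, so $Q\ll_\ell(\log V)^\ell$. Apply Lemma~\ref{lem:primes} with $N=p_0N_XD_E$ to get $p$, and then with $pN$ to get $p'$. Both primes are $\ll_{\ell,\eps}D_E^{1/2}V^\eps$. Theorem~\ref{thm:volume} and Proposition~\ref{prop:genus} give $g(C)\gg_{\ell,\eps}V^{1-3\eps}/D_E$. Since $\eps$ is arbitrary, this is the stated bound. Lemma~\ref{lem:prasad} gives the exponents $1/2$ and $1/3$.
\end{step}

\begin{step}
\textit{Smaller split primes.}
In case (i), use the second part of Lemma~\ref{lem:primes}. In case (ii), the primes that split completely in $\QQ(\sqrt\beta)$ have positive density. So two of them are $\ll_{\ell,\beta}\log V$ and do not divide $p_0N_X$. The primes of $K$ above them split in $F$ and have norm $\ll_{\ell,\beta}(\log V)^\ell$.

In case (iii), we use Linnik's large sieve argument, with constants depending on $K_0$ and $\eps$. Consider the fields with $y<D\le2y$, and their quadratic characters $\chi$ over $K_0$. Put $x=y^\eps$ and $j=\lceil2/\eps\rceil$. Let $n\asymp x/\log x$ be the number of primes of $K_0$ of norm at most $x$. The large sieve over $K_0$ \cite{Hux70} gives
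\[
\sum_\chi\Big|\sum_{\norm\pp\le x}\chi(\pp)\Big|^{2j}\ll(x^j+y^2)\,n^j .
\]
So the inner sum has absolute value at most $n/2$, apart from $O((\log y)^j)$ fields. These form the exceptional set. Any other field has at least $n/4-O(\log y)$ split primes of norm at most $x$. If $y$ is large and $\log V\le x^{1/2}$, two of them lie above distinct primes not dividing $p_0N_X$, and Theorem~\ref{thm:volume} applies with $q,q'\le D^\eps$. Otherwise $D\ll V^\eps$, and Step 1 suffices.
\end{step}

\begin{step}
\textit{The upper bound.}
Let $X'$ be the torsion-free cover used in Proposition~\ref{prop:genus}. Its canonical class $K_{X'}$ is ample, so $5K_{X'}$ is very ample \cite{Bom73}. A very general member of $|5K_{X'}|$ is a smooth non-special curve of genus $1+15K_{X'}^2\ll_\ell V$. Its image in $X$ is non-special and has no larger genus.\qed
\end{step}

\subsection{Proof of Theorem~\ref{thm:picard}}
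\setcounter{step}{0}

Let $B$ be a quaternion algebra over $K$ that is split at $\sigma_1$ and at no other real place. For a maximal order $\OO\subset B$, the area formula \cite[Chapter 39]{Voi21} reads
\begin{equation}\label{eq:area}
\vol(\OO^1\backslash\BB^1)=\frac{8\pi\,\zeta_K(2)\,D^{3/2}}{(4\pi^2)^\ell}\prod_{\pp\mid\operatorname{disc}B}(\norm\pp-1).
\end{equation}

\begin{step}
\textit{The lower bounds.}
We may assume that $D$ is large in terms of $\ell$. Part (b) follows from Theorem~\ref{thm:nonspecial} and $V\gg_\ell D^4$. It implies (a) for non-special curves.

A special curve $C$ is the image of a complex line $v^\perp$ whose stabilizer $\Lambda\subset\Gamma$ acts cocompactly on it. The fixed space of $[\Lambda,\Lambda]$ is $\CC v$, so we may take $v\in F^3$. The eigenvalues of $\Lambda$ on $v$ are units of $F$ of absolute value $1$ everywhere, hence roots of unity. So a subgroup of index $O_\ell(1)$ lies in $\SU(v^\perp)(K)=B^1$, for an algebra $B$ as above. This subgroup preserves a lattice, so it lies in a maximal order. By \eqref{eq:area}, $\vol(C)\gg_\ell D^{3/2}$. Proposition~\ref{prop:genus} completes the proof of (a).
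\end{step}

\begin{step}
\textit{Sharpness.}
Given $K$, choose $B$ as above, ramified at no finite prime or at one prime above $2$, according to the parity of $\ell$. Choose a CM extension $F\subset B$ and a maximal order $\OO\supset\OO_F$. On the left $F$-space $B\oplus F$, take the Hermitian form $h=\mathrm{nrd}\oplus\norm_{F/K}$. It has the signatures required in \eqref{pic}.

By Steinitz's theorem, $\OO\oplus\mathfrak a$ is a free $\OO_F$-module for some ideal $\mathfrak a$. In a basis of this module, $\OO^1$ acts by right multiplication on $B$ as a subgroup of $\SU(h)\cap\SL_3(\OO_F)$. Hence $\OO^1\backslash\BB^1$ maps onto a special curve in $X$. By \eqref{eq:area} and $\zeta_K(2)\le\zeta(2)^\ell$, this curve has genus at most
\[
1+\frac{\vol(\OO^1\backslash\BB^1)}{4\pi}\le1+\frac{2D^{3/2}}{12^{\ell}}\le D^{3/2}.
\]
This proves (c).\qed
\end{step}

\end{document}
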